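\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\sc Example}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bL{\mathbb{L}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\w{\omega}
\def\e{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Busemann functions in every dimension]{Busemann functions and coalescence\\ for directed polymers in every dimension}
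\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60K35, 60K37, 82B44.}
\keywords{Directed polymer, last-passage percolation, Busemann function, cocycle, Doob $h$-transform, coalescence, one force--one solution principle, nonrandom fluctuations.}

\begin{abstract}
We consider directed polymers with bounded steps on $\bZ^{1+d}$, for arbitrary $d$. The i.i.d.\ weights are convex functions of Gaussian variables and have more than $4d$ finite moments. If some higher moment is infinite, as for Pareto weights, we prove that for every temperature and every tilt there is exactly one adapted Busemann cocycle. It is a function of the environment, it is the Ces\`aro limit of logarithmic ratios of partition functions, and it minimizes the cocycle variational formula for the free energy. Independent semi-infinite polymers driven by it meet infinitely often. At zero temperature, the Busemann geodesics from all sites coalesce. For light-tailed weights in the same class the conclusions hold unless the nonrandom fluctuations of the free energy are subpolynomial. The proofs use neither planarity nor any assumption on the limit shape.
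\end{abstract}

\maketitle

\section{Introduction}

This section explains the problem, defines the polymer model and the cocycles attached to it, and lists the contents of the paper.

\subsection{Background}

The quenched free energy of a random walk with kernel $p$ in a random potential $V$ satisfies
\begin{equation}\label{cocycleformula}
g=\inf_F\ \P\text{-}\esssup_\w\ \log\sum_z p(z)e^{V(\w,z)+F(\w,z)},
\end{equation}
where $F$ ranges over centered stationary cocycles \cite{RSY13,GRS16}. Rassoul-Agha, Sepp\"al\"ainen and Yilmaz \cite{RSY} studied the entropy in the formula dual to \eqref{cocycleformula}, in the setting of random walk in a dynamic random environment. They showed that in weak disorder the optimal walk is a Doob transform of the original one by a positive function of the environment. The structure of the optimal walk beyond weak disorder is left open in \cite[Section 3.8]{RSY}.

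In strong disorder one expects the positive function to be replaced by a Busemann function, that is, by a limit of logarithmic ratios of partition functions. This raises three questions. Does the limit exist? Is it the only solution of the corresponding cell problem? Do the semi-infinite paths that it generates coalesce? For random Hamilton--Jacobi equations, existence and uniqueness go by the name of the one force--one solution principle, which Bakhtin and Khanin \cite{BK} conjectured in every dimension.

Much is known in $1+1$ dimensions, where paths are ordered and cannot cross without meeting. For $d\ge2$ in strong disorder, we know of no i.i.d.\ environment for which any of the three questions has been answered. We answer them in every dimension for a class of weights with power tails of arbitrarily high order, with convergence understood in the Ces\`aro sense. For Gaussian and exponential weights we reduce them to the positivity of one fluctuation exponent.

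\subsection{The model}

Let $d\ge1$. A site $u\in\bZ^{1+d}$ has a time coordinate $t(u)$. Fix a finite set of steps $\cR\subset\{1\}\times\bZ^d$ and a strictly positive probability vector $p$ on $\cR$. We assume that $\cR$ generates the group $\bZ^{1+d}$. This is no restriction, since otherwise we pass to the subgroup it generates. A \emph{path} is a sequence of sites with increments in $\cR$, and $\bL_+$ is the set of sites that paths from the origin can reach.

Let $(G_u)$ be i.i.d.\ standard Gaussian variables. Throughout the paper the weights satisfy
\begin{equation}\label{weights}
\w_u=\varphi(G_u),\qquad \varphi:\bR\to\bR\text{ is convex},\qquad \E|\w_0|^\theta<\infty\text{ for some }\theta>4d.
\end{equation}
\emph{Layer} $n$ is the family $(\w_u:t(u)=n)$. The point-to-point partition function is
\begin{equation}\label{Z}
Z(u,v)=\sum_{\gamma}\ \prod_{i\ge1}p(\gamma_i-\gamma_{i-1})\,e^{\w_{\gamma_i}},
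\end{equation}
where $\gamma$ runs over paths from $\gamma_0=u$ to $v$. It depends only on the layers in $(t(u),t(v)]$. An inverse temperature $\beta$ is included by replacing $\varphi$ with $\beta\varphi$. A tilt $\rho$ is included by replacing $p(z)$ with a multiple of $p(z)e^{\langle\rho,z\rangle}$.

A \emph{terminal condition} is a random field $f$ on $\bZ^d$, independent of $\w$, with stationary increments and with
\[
f(0)=0,\qquad \E f(x)=0,\qquad \E\max_{|x|\le n}|f(x)|=o(n).
\]
The basic example is $f=0$. Put $Z_n^f(u)=\sum_xZ(u,(n,x))e^{f(x)}$. The free energy and the \emph{nonrandom fluctuation} are
\[
g=\lim_{n\to\infty}\frac1n\E\log Z^0_n(0),\qquad
\Delta_n=ng-\max_{t(w)=n}\E\log Z(0,w).
\]
Lemma \ref{apriori} shows that $g$ is finite and $\Delta_n\ge0$. Our main hypothesis is that at least one of the following holds:
\begin{equation}\label{P}
\text{(i)}\ \ \E[(\w_0^+)^\alpha]=\infty\text{ for some }\alpha<\infty;\qquad\quad
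\text{(ii)}\ \ \limsup_{n\to\infty}\frac{\log^+\Delta_n}{\log n}>0.
\end{equation}
Condition (i) does not involve the temperature, the tilt or the steps.

\begin{example}\label{examples}
An exponential variable is a convex increasing function of a Gaussian one, because the Gaussian tail is log-concave. The same is therefore true of every continuous law on $[0,\infty)$ with a log-convex tail. In particular, \eqref{weights} and \eqref{P}(i) hold when
\[
\P(\w_0>x)=(1-\e)e^{-x}+\e(1+x)^{-\alpha}\quad(x\ge0),\qquad 0<\e\le1,\quad\alpha>4d.
\]
Under \eqref{P}(i) the annealed free energy is infinite, so the disorder is strong at every temperature.
\end{example}

\subsection{Correctors and Doob transforms}

\begin{definition}\label{corrector}
A \emph{corrector} is a family of integrable random variables $B(u,v)$, $u,v\in\bZ^{1+d}$, defined on any probability space that carries $\w$, with these properties.
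\begin{itemize}
\item[(a)] $B(u,v)+B(v,w)=B(u,w)$.
\item[(b)] $\sum_{z\in\cR}p(z)e^{\w_{u+z}-B(u,u+z)}=1$ for every $u$.
\item[(c)] For every $n$, the variables $B(u,v)$ with $t(u),t(v)\ge n$, together with the layers after $n$, are independent of the layers up to $n$.
\item[(d)] $\E B(u,u+z)\le g$ for all $u$ and all $z\in\cR$.
\end{itemize}
\end{definition}

Neither stationarity nor measurability with respect to $\w$ is required. By (b),
\[
\pi^B(u,u+z)=p(z)e^{\w_{u+z}-B(u,u+z)}
\]
is a transition kernel. We call the Markov chain with this kernel the \emph{$B$-walk}. It is a semi-infinite polymer: conditioned on two of its sites, the path between them has the point-to-point polymer law.

\subsection{Content and organization of the article}

Section \ref{sec:prev} reviews earlier work and states the three classical theorems that we use. Section \ref{sec:results} contains the results, followed by remarks and open problems. The proofs are arranged as follows:
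\begin{itemize}
\item[(i)] comparison of random and nonrandom fluctuations (Section \ref{sec:fluct});
\item[(ii)] meeting of polymers with different boundary data (Section \ref{sec:meet});
\item[(iii)] existence, uniqueness and coalescence (Section \ref{sec:exist});
\item[(iv)] zero temperature (Section \ref{sec:zero}).
\end{itemize}
Appendix \ref{app} proves an a priori bound on $\Delta_n$.

\section{Summary of previous results}\label{sec:prev}

\subsection{Busemann functions}

The study of Busemann functions in planar growth models began with Newman \cite{New} and Licea and Newman \cite{LN}. Damron and Hanson \cite{DH} constructed them as weak limits of Ces\`aro averages. For planar directed models see \cite{GRSY,GRS17,JR}, and for the one-dimensional Burgers equation see \cite{BCK,BL}. The planar theory has recently advanced further. Bigeodesics have been ruled out in first-passage percolation \cite{OAI1}, and limit shapes have been shown to be differentiable \cite{OAI2,JRS}.

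For $d\ge2$, the weak disorder phase is understood through the limit of the partition function martingale \cite{CY}; see \cite{JL} for the extent of this phase. Formula \eqref{cocycleformula} has a minimizer \cite{RSYb}, but a minimizer need not satisfy the equality in Definition \ref{corrector}(b). Groathouse, Janjigian and Rassoul-Agha \cite{GJR} constructed cocycles satisfying this equality in all dimensions. Their cocycles are subsequential weak limits on an extended probability space, and the construction does not show that they are unique or determined by the environment. Alexander \cite{Ale23} studied geodesics in general dimension under unproven assumptions on curvature and fluctuations. His coalescence theorem is planar.

\subsection{Results used in the proofs}

\begin{itemize}
\item \emph{Ehrhard's theorem} \cite{Ehr}. A convex function of a standard Gaussian vector has the law of $\psi(G)$, where $G$ is a standard Gaussian variable and $\psi:\bR\to\bR$ is convex and nondecreasing.
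\item \emph{Harris' inequality} \cite{Har}. If $X\ge0$ is a nonincreasing and $Y\ge0$ a nondecreasing function of finitely many independent real random variables, then $\E[XY]\le\E[X]\,\E[Y]$.
\item \emph{The Stromquist--Woodall theorem} \cite{SW}. Given $r$ nonatomic probability measures on an interval and $\lambda\in[0,1]$, there is a union of at most $r$ subintervals to which each of them gives mass $\lambda$.
\end{itemize}

\section{Results}\label{sec:results}

\subsection{Existence and uniqueness of the Busemann function}

\begin{theorem}\label{main}
Assume \eqref{weights} and \eqref{P}.
\begin{itemize}
\item[(a)] There is a corrector $B$ that is a translation covariant function of $\w$. It satisfies $\E B(u,u+z)=g$ for every $z\in\cR$.
\item[(b)] Every corrector equals $B$ almost surely.
\item[(c)] For every terminal condition $f$ and all sites $u,v$,
\[
\lim_{N\to\infty}\frac1N\sum_{n=N+1}^{2N}\E\bigl|\log Z_n^f(u)-\log Z_n^f(v)-B(u,v)\bigr|=0.
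\]
\end{itemize}
\end{theorem}

By (c), the ratios converge along a set of lengths of density one.

\begin{corollary}\label{cor}
Under the same assumptions, the centered cocycle $F(\w,z)=g-B(0,z)$ minimizes \eqref{cocycleformula} for the potential $V(\w,z)=\w_z$, and the sum in \eqref{cocycleformula} equals $e^g$ almost surely. Along a set of lengths $n$ of density one, the law of any fixed number of initial steps of the point-to-level polymer converges in probability to that of the $B$-walk.
\end{corollary}

\subsection{Coalescence}

\begin{theorem}\label{coal}
Assume \eqref{weights} and \eqref{P}. For almost every $\w$, two independent $B$-walks started from any two sites have infinitely many sites in common almost surely.
\end{theorem}

In particular, the $B$-walks from any two sites can be coupled so that they eventually agree.

\subsection{Zero temperature}

In directed last-passage percolation the sums over paths, endpoints and steps in \eqref{Z}, in $Z^f_n$ and in Definition \ref{corrector}(b) are replaced by maxima. The quantities $g$ and $\Delta_n$ are redefined accordingly. The \emph{$B$-geodesic} from a site repeatedly takes the step that attains the maximum in Definition \ref{corrector}(b).

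\begin{theorem}\label{zero}
At zero temperature, assume \eqref{weights} and \eqref{P}, and let $\varphi$ be strictly increasing. Then there is a corrector $B$ that is a translation covariant function of $\w$, and every corrector equals $B$ almost surely. For every terminal condition $f$, all sites $u,v$ and all $\e>0$,
\[
\lim_{N\to\infty}\frac1N\sum_{n=N+1}^{2N}\P\bigl(|\log Z_n^f(u)-\log Z_n^f(v)-B(u,v)|>\e\bigr)=0.
\]
Almost surely, the $B$-geodesics from any two sites coalesce.
\end{theorem}

\subsection{Random versus nonrandom fluctuations}

Hypothesis \eqref{P} is used only through the next theorem. It says that, along some sequence of endpoints, the random fluctuations are at least comparable to the distance between the median and the linear term. For $w\in\bL_+$ define the \emph{cost}
\[
c(w)=t(w)\,g-\operatorname{median}\bigl(\log Z(0,w)\bigr).
\]

\begin{theorem}\label{fluct}
Assume \eqref{weights} and \eqref{P}, at positive or zero temperature. There are $\eta>0$, sites $w_j\in\bL_+$ with $t(w_j)\to\infty$, and numbers $s_j\to\infty$ such that $c(w_j)\le2s_j$ and
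\[
\P\Bigl(\log Z(0,w_j)\ge\operatorname{median}\bigl(\log Z(0,w_j)\bigr)+s_j\Bigr)\ge\eta.
\]
\end{theorem}

\subsection{Additional remarks and open problems}

\subsubsection{The method}
Theorem \ref{fluct} and Gaussian convexity show that, with probability bounded below, a slab of the environment contains a path that is better than typical by any given multiple of $s_j$. Harris' inequality shows that the environment off such a path is no better than typical. Every polymer whose boundary data have the correct mean must then touch the path, and two polymers that touch can exchange their initial segments.

Several ingredients come from earlier work. Forcing geodesics together by a favorable local event is a standard device in solvable planar models; see for example \cite{BSS}. The use of Ehrhard's theorem to bound upper tails from below appears in \cite{Val}. Bounding nonrandom fluctuations through path skeletons goes back to Alexander \cite{Ale97}. Cutting a path to realize a prescribed fraction of its displacement is an idea of Burago \cite{Bur}, applied to first-passage percolation by Tessera \cite{Tes}. The averaging over lengths follows \cite{DH}.

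\subsubsection{What is not proved}
For Gaussian or exponential weights our theorems are conditional on \eqref{P}(ii). This condition is expected in the Kardar--Parisi--Zhang regime, but we do not prove it. Some such hypothesis is necessary in Theorem \ref{coal}, because in weak disorder two independent polymers meet only finitely often \cite{CY}. We do not know whether the averaging over $n$ in Theorem \ref{main}(c) can be removed. Finally, the logarithm of a nontrivial transition probability is bounded above and so is not of the form \eqref{weights}. Our results therefore concern the polymer models that motivate \cite{RSY}, and not its random walk model.

\section{Random versus nonrandom fluctuations}\label{sec:fluct}

From now on we subtract a constant from $\varphi$ so that $g=0$. Write $T(u,v)=\log Z(u,v)$. Then $T(u,w)\ge T(u,v)+T(v,w)$. For $w\in\bL_+$ the variable $T(0,w)$ is a convex function of finitely many $G_u$. By Ehrhard's theorem it has the law of $\psi_w(G)$ with $\psi_w$ convex and nondecreasing. Thus $c(w)=-\psi_w(0)$, and Jensen's inequality gives
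\begin{equation}\label{meanmedian}
0\le\Delta_{t(w)}\le-\E T(0,w)\le c(w).
\end{equation}
Set $c(w)=\infty$ for $w\notin\bL_+$.

We will show that \eqref{P} is incompatible with
\begin{equation}\label{tight}
\lim_{h\to\infty}\ \sup_{w\in\bL_+}\P\bigl(T(0,w)\ge h-\tfrac12c(w)\bigr)=0.
\end{equation}
This proves Theorem \ref{fluct}. Indeed, if \eqref{tight} fails, there are $\eta>0$, $h_j\to\infty$ and $w_j$ for which the probability in \eqref{tight} is at least $\eta$, and we take $s_j=h_j+c(w_j)/2$. The times $t(w_j)$ diverge because each level contains only finitely many sites of $\bL_+$.

\emph{We assume \eqref{tight} for the rest of this section.} The plan is to grow convex sets of sites of small cost. If the growth ever stops, costs must increase almost linearly in time, which contradicts Lemma \ref{apriori}. If it never stops, costs are subpolynomial, which contradicts \eqref{P}.

\subsection{Cells}

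\begin{lemma}\label{sums}
For each $j\ge1$ and all large enough $h$, a sum of $j$ sites of cost at most $h$ has cost at most $4jh$.
\end{lemma}

\begin{proof}
Let $w$ be the sum. By concatenation and independence, $\P(T(0,w)\ge-jh)\ge2^{-j}$. If $c(w)\ge4jh$, then $h-c(w)/2\le-jh$. This contradicts \eqref{tight} for large $h$.
\end{proof}

Fix a cube $Q$ centered at the origin that contains $\cR$ and $[-2,2]^{1+d}$. Let $K\supset Q$ be compact, convex and symmetric, and let $\|\cdot\|_K$ be the norm with unit ball $K$. Every step has norm at most one. Since $\frac12K+[-1,1]^{1+d}\subset K$, rounding coordinates gives the following three facts.
\begin{itemize}
\item[(G1)] For $N\ge1$, the number of sites in $NK$ is comparable to $N^{1+d}\vol K$, with constants that depend only on $d$.
\item[(G2)] Every site $x\in jK$, with $j\ge1$ an integer, is a sum of $2j$ sites of $K$. To see this, take the successive differences of the points $\lfloor ix/(2j)\rfloor$, $0\le i\le2j$.
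\item[(G3)] The convex hull of the sites of $K$ contains $\frac12K$.
\end{itemize}

A \emph{cell} is a triple $(K,a,h)$, with $K$ as above, $a\in\bZ^{1+d}$ and $h\ge1$, such that
\[
c\le h\quad\text{on}\quad A:=(a+K)\cap\bZ^{1+d}.
\]
We call $h$ the \emph{level} of the cell. Given a cell and $N\ge1$, put $U=NK\cap\bZ^{1+d}$ and
\[
c_1(w)=\min_{b\in A}c(w+b),\qquad c_2(w)=\min_{b\in A}c_1(w+b).
\]
For a site $y$, let $\cE_y$ be the event that
\begin{equation}\label{Ey}
T(u,v)<3h-\tfrac12c_2(v-u)\quad\text{for all }u\in U,\ v\in y+U\text{ with }v-u\in\bL_+.
\end{equation}

\begin{lemma}\label{maximal}
For each $N$ there is $h(N)$ such that $\P(\cE_y)\ge7/8$ for every $y$ and every cell of level $h\ge h(N)$.
\end{lemma}

\begin{proof}
For a site $v'$, let $E(v')$ be the event that some $u\in U$ with $v'-u\in\bL_+$ satisfies $T(u,v')\ge2h-\frac12c_1(v'-u)$.

On $\cE_y^c$, choose a pair $(u,v)$ that violates \eqref{Ey} with $t(v)$ minimal, breaking ties by a fixed rule. The event that a given pair is chosen depends only on the layers up to $t(v)$. Hence, for each $b\in A$, the conditional probability that $T(v,v+b)\ge-h$ is at least $1/2$. When this happens, $E(v+b)$ occurs. Therefore
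\[
\sum_{v'\in y+U+A}\P(E(v'))\ge\tfrac12|A|\,\P(\cE_y^c).
\]
Now fix $v'$. On $E(v')$, choose a witness $u$ with $t(u)$ maximal. This choice depends only on the layers after $t(u)$. Extending backward from $u$ to $u-b$ in the same way gives
\[
\sum_{u'\in U-A}\P\bigl(T(u',v')\ge h-\tfrac12c(v'-u'),\ v'-u'\in\bL_+\bigr)\ge\tfrac12|A|\,\P(E(v')).
\]
By (G1), $|U\pm A|\le CN^{1+d}|A|$. So $\P(\cE_y^c)$ is at most $CN^{2+2d}$ times the supremum in \eqref{tight}.
\end{proof}

\subsection{Enlarging a cell}

Let $r=|\cR|$, and set
\[
k_0=10r+4,\qquad C_1=4(9r+4)(12r+10).
\]
For a cell $\cC=(K,a,h)$ and a site $w$, define
\[
\cC_w=\bigl(K+[-w/2,w/2],\ k_0a+\lfloor w/2\rfloor,\ C_1h\bigr),
\]
where $[-w/2,w/2]$ is a line segment. Let $Z^U(u,v)$ be the contribution to $Z(u,v)$ of the paths that stay in $U$. In the next two lemmas, \emph{$h$ is large} means that $h$ exceeds a constant depending on $N$, and also that $\log|U|\le h/(8r)$.

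\begin{lemma}\label{enlarge}
Let $h$ be large. If for some realization in $\cE_0$ there are $u,v\in U$ with $Z^U(u,v)\ge e^{-h}$, then $\cC_{v-u}$ is a cell.
\end{lemma}

\begin{proof}
Put $w=v-u$ and fix $\lambda\in[0,1]$. Interpolate a path from $u$ to $v$ linearly. For each type of step that it uses, take the uniform measure on the times at which it makes that step. The Stromquist--Woodall theorem gives at most $r$ time intervals over which the total increment of the path is $\lambda w$. Rounding their endpoints to integers produces sites $u=u_0,u_1,\dots,u_{2r+1}=v$, in order along the path and possibly repeated, such that
\begin{equation}\label{chord}
\sum_{i=1}^r(u_{2i}-u_{2i-1})-\lambda w\in2rK.
\end{equation}
Consequently $Z^U(u,v)$ is at most the sum of $\prod_iZ(u_i,u_{i+1})$ over the tuples in $U^{2r}$ that satisfy \eqref{chord}. One of these tuples has
\[
\sum_{i=0}^{2r}T(u_i,u_{i+1})\ge-h-2r\log|U|\ge-2h.
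\]
By \eqref{Ey}, each of its increments satisfies $c_2(u_{i+1}-u_i)\le(12r+10)h$. For $1\le i\le r$, choose $b_i,b_i'\in A$ such that the site
\[
x_i=u_{2i}-u_{2i-1}+b_i+b_i'
\]
has cost at most $(12r+10)h$.

Let $x$ be a site of $k_0a+\lfloor w/2\rfloor+K+[-w/2,w/2]$. Then $x\in k_0a+\lambda w+2K$ for some $\lambda\in[0,1]$. With $x_i$ constructed for this $\lambda$, \eqref{chord} gives
\[
x-\sum_{i=1}^rx_i\in(8r+4)a+(4r+2)K.
\]
By (G2), the left side is a sum of $8r+4$ sites of $A$. So $x$ is a sum of $9r+4$ sites of cost at most $(12r+10)h$, and Lemma \ref{sums} gives $c(x)\le C_1h$.
\end{proof}

Fix an integer $M\ge2C_1^{1+d}$. If $w$ is a site with $2M\le\|w\|_K\le2M+1$ and $\cC_w$ is a cell, we call $\cC_w$ an \emph{enlargement} of $\cC$. Its convex set $K'$ satisfies
\begin{equation}\label{growth}
K\subset K'\subset(M+2)K,\qquad\vol K'\ge M\vol K.
\end{equation}
The volume bound holds because $K'$ contains $M$ translates of $K$ with disjoint interiors. A cell that has no enlargement is \emph{stuck}.

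\begin{lemma}\label{stuck}
Let $(K,a,h)$ be stuck, let $n\ge8$ be an integer, let $N=(2M+1)n$, and let $h$ be large. Then every site $w$ with $c(w)<nh/2$ lies in $NK$.
\end{lemma}

\begin{proof}
Let $w\in\bL_+\setminus NK$. Along a path from $u_0=0$ to $w$, let $u_i$ be the first site after $u_{i-1}$ with $\|u_i-u_{i-1}\|_K\ge2M$. This norm is then at most $2M+1$. The sites $u_1,\dots,u_n$ exist, and the path stays in $U$ until it reaches $u_n$.

On $\cE_0$, Lemma \ref{enlarge} gives $Z^U(u_{i-1},u_i)<e^{-h}$, since the cell is stuck. On $\cE_w$ we have $Z(u_n,w)\le e^{3h}$. Summing over $u_1,\dots,u_n$, we find that with probability at least $3/4$,
\[
T(0,w)\le n\log|U|-nh+3h\le-nh/2.
\]
Hence $c(w)\ge nh/2$.
\end{proof}

Suppose that $(K,a,h)$ is stuck and that $(K',a',h')$ is a cell with $h'\ge h$. Apply Lemma \ref{stuck} with $n=\lceil8h'/h\rceil$. For each site $x\in K'$, both $a'+x$ and $a'-x$ lie in $NK$, and therefore so does $x$. By (G3),
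\begin{equation}\label{contain}
K'\subset54M\,(h'/h)\,K.
\end{equation}
This is valid for ratios $h'/h$ in any fixed bounded range, once $h$ is large.

\subsection{Proof of Theorem \ref{fluct}}

Let $\kappa<1$ be the exponent in Lemma \ref{apriori}. Choose $\e>0$ with $\kappa(1+2\e)<1$, and then an integer $n\ge8$ with $n^\e\ge54M$. Write $\tau(K)=\max_{x\in K}t(x)$.

\emph{Step 1: a sequence of cells.} Since $\cR$ generates the lattice, some lattice translate $a_0+Q$ has all its sites in $\bL_+$. So $(Q,a_0,h_0)$ is a cell for every large $h_0$. Starting from it, apply the following rule indefinitely.
\begin{itemize}
\item If the current cell is not stuck, replace it by an enlargement.
\item If the current cell $(K,a,h)$ is stuck, replace it by $(nK,2na,8nh)$. This is a cell by (G2) and Lemma \ref{sums}.
\end{itemize}
Each move at least doubles the level and multiplies the volume by a bounded factor. Hence $\log\vol K\le C\log h$ along the sequence, with $C$ depending only on $M$, $n$ and $Q$. The lemmas will be applied only with values of $j$, $N$ and $h'/h$ that are bounded in terms of $M$ and $n$. We may thus choose $h_0$ so that all their largeness conditions hold throughout.

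\emph{Step 2: no cell of the sequence is stuck.} Suppose that $(K,a,h)$ is stuck. After the dilation and $j$ subsequent enlargements, the level is $8nC_1^jh$ and the volume is at least $M^jn^{1+d}\vol K$. By \eqref{contain},
\[
M^j\le(432MC_1^j)^{1+d},\qquad\text{so}\qquad2^j\le(432M)^{1+d}.
\]
The first $j$ that violates the last inequality therefore cannot be reached, and another stuck cell $(K',a',h')$ appears after a bounded number of moves. Since $h'/h\ge n$, \eqref{contain} gives
\[
\tau(K')\le54M(h'/h)\tau(K)\le(h'/h)^{1+\e}\tau(K).
\]
Iterating, we obtain stuck cells of arbitrarily large level with $\tau(K)\le C'h^{1+\e}$, for a fixed $C'$. For these cells, Lemma \ref{stuck} with $n=8$ shows that
\[
c(w)<4h\quad\Longrightarrow\quad t(w)\le24MC'h^{1+\e}.
\]
But Lemma \ref{apriori} provides a site with $t(w)=\lceil h^{1+2\e}\rceil$ and $c(w)\le Ch^{\kappa(1+2\e)}$. This is a contradiction for large $h$.

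So the sequence consists of successive enlargements $(K_i,a_i,h_i)$, with
\[
h_i=C_1^ih_0,\qquad\vol K_i\ge M^i.
\]
The constant $C_1$ does not depend on $M$, and $M$ can be taken arbitrarily large. Below, constants other than $C_1$ may depend on $M$ but not on $i$.

\emph{Step 3: \eqref{P}(i) fails.} Apply Lemma \ref{maximal} with $N=2$, and use \eqref{Ey} for single steps. With probability at least $7/8$, every weight in $K_i$ is at most $3h_i+C$. By independence and (G1),
\[
\P(\w_0>3h_i+C)\le CM^{-i}.
\]
Thus $\E[(\w_0^+)^\alpha]<\infty$ for all $\alpha<\log M/\log C_1$, and hence for all $\alpha$.

\emph{Step 4: \eqref{P}(ii) fails.} Put $\tau_i=\tau(K_i)$ and $\sigma_i=t(a_i)$. By \eqref{growth}, $\tau_i\le\tau_{i+1}\le(M+2)\tau_i$. Also $\sigma_{i+1}\le k_0\sigma_i+\tau_{i+1}$, so $\sigma_i\le CC_1^i\tau_i$. The sites of $a_i+K_i$ lie in $\bL_+$ at times at most $\sigma_i+\tau_i$. Counting them gives
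\begin{equation}\label{taulower}
\tau_i\ge C^{-1}M^{i/(1+d)}C_1^{-i}.
\end{equation}
Every integer $m$ with $|m-\sigma_i|\le\tau_i/2$ is the time of a site of $a_i+K_i$. In particular $\sigma_i\ge\lfloor\tau_i/2\rfloor$, and $\Delta_m\le h_i$ for such $m$ by \eqref{meanmedian}. If $C_2$ is a large enough constant, every integer $m\ge m_i:=C_2C_1^{2i}\tau_i$ is a sum of $\lfloor m/\sigma_i\rfloor$ such times. The sequence $\Delta_m$ is subadditive, so for $m_i\le m<m_{i+1}$,
\[
\Delta_m\le Ch_i\,m_{i+1}/\tau_i\le CC_1^{3i}.
\]
Together with \eqref{taulower} and $m\ge\tau_i$, this yields
\[
\limsup_{m\to\infty}\frac{\log^+\Delta_m}{\log m}\le\frac{3\log C_1}{(1+d)^{-1}\log M-\log C_1}.
\]
The right side tends to zero as $M\to\infty$.

Thus \eqref{tight} contradicts both alternatives in \eqref{P}. This proves the theorem at positive temperature. The argument used only convexity, independence of the layers, superadditivity, Lemma \ref{apriori}, and bounds of $Z$ by sums of products over intermediate sites. All of these hold at zero temperature as well. \qed

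\section{Meeting of polymers}\label{sec:meet}

A \emph{solution up to time $n$} is a positive random function $H$ on the sites with $0\le t(u)\le n$ such that
\[
H(u)=\sum_{z\in\cR}p(z)e^{\w_{u+z}}H(u+z)\qquad\text{when }t(u)<n.
\]
A pair of solutions $(H,H')$ is \emph{adapted} if their values at time $n$ are jointly independent of layers $1,\dots,n$.

For a positive function $\phi$ on the sites of time $L$, let $\mu_\phi$ be the probability measure on paths from the origin to time $L$ that is proportional to
\[
\phi(\gamma_L)\prod_{i=1}^Lp(\gamma_i-\gamma_{i-1})e^{\w_{\gamma_i}}.
\]
If $\phi$ is the restriction of a solution $H$, we write $\mu_H$. The measures $\mu_H$ for different $L$ are consistent. Let $\cN_{l,L}(\phi,\phi')$ be the probability that independent paths drawn from $\mu_\phi$ and $\mu_{\phi'}$ have no common site at the times in $(l,L]$.

\begin{proposition}\label{meet}
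Assume \eqref{weights} and \eqref{P}, and let $g=0$. For every $\e>0$ and $l\ge1$ there are sites $w_1,\dots,w_J\in\bL_+$, with times $L_j=t(w_j)$ and $l=L_0<L_1<\dots<L_J$, that have the following property. Let $(H,H')$ be an adapted pair of solutions up to time $L_J$ such that
\begin{equation}\label{excess}
\E\log\frac{H(0)}{H(w_j)}\le1\quad\text{and}\quad\E\log\frac{H'(0)}{H'(w_j)}\le1\qquad(1\le j\le J).
\end{equation}
On the sites of time $L_j$, put $\phi_j=\min\{H/H(w_j),\,H'/H'(w_j)\}$. Then
\[
\E\min_{1\le j\le J}\bigl[\cN_{L_{j-1},L_j}(\phi_j,H)+\cN_{L_{j-1},L_j}(\phi_j,H')\bigr]\le\e.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: choice of scales.} We may assume that $\e<1$ and that $\eta<1/2$ in Theorem \ref{fluct}. Put $\delta=\e/8$ and $\lambda=3/\delta$. Define $\zeta>0$ by $\P(G\ge\zeta)=\eta$, and choose $\zeta'\ge\zeta$ with $\P(G>\zeta')\le\delta$. Set
\[
q=\tfrac12\P\bigl(G\ge\zeta'+(\lambda+3)\zeta\bigr),\qquad J=\lceil q^{-1}\delta^{-2}\rceil.
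\]
Given $L_{j-1}$, let
\[
W_j=\sum_{i=1}^{L_{j-1}}\max\{|\w_u|:u\in\bL_+,\ t(u)=i\}.
\]
Choose $(w_j,s_j)$ from the sequence in Theorem \ref{fluct}, so far out that $L_j>L_{j-1}$, $s_j\ge1$, and
\begin{equation}\label{scales}
\P(W_j>s_j)\le q,\qquad e^{-s_j}+2\,\E W_j/s_j\le q\delta.
\end{equation}
In Steps 2--4 we fix $j$ and drop it from $w$, $s$, $W$ and $\phi$. We call layers $1,\dots,L_{j-1}$ \emph{early}, and the layers in $(L_{j-1},L_j]$ the \emph{slab}.

\emph{Step 2: two tail bounds.} Let $T=T(0,w)$ and $\psi=\psi_w$. Theorem \ref{fluct} gives $\psi(\zeta)\ge\psi(0)+s$. By convexity, the slope of $\psi$ is at least $s/\zeta$ to the right of $\zeta$. With $y=\psi(\zeta')+\lambda s$, it follows that
\begin{equation}\label{uppertail}
\P(T\ge y+3s)\ge2q.
\end{equation}
Let $\hat H=H/H(w)$. The variable $\log\hat H(0)-T$ is nonnegative. By \eqref{excess} and \eqref{meanmedian}, its mean is at most $1+c(w)\le3s$. Markov's inequality gives
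\begin{equation}\label{typical}
\P(\log\hat H(0)\ge y)\le\P(T>\psi(\zeta'))+3/\lambda\le2\delta.
\end{equation}
The same bound holds for $H'$.

\emph{Step 3: a weight that favors good slabs.} Let $Y=\sum_{t(v)=L_j}Z(0,v)\phi(v)$. Since $\phi(w)=1$ and $\phi\le\hat H$,
\[
e^T\le Y\le\hat H(0).
\]
Let $\tilde Y$ and $\tilde T$ be $Y$ and $T$ computed with the early weights set to zero. Then $|\log Y-\log\tilde Y|\le W$ and $|T-\tilde T|\le W$. For real $x$, put
\[
\Phi=\min(e^{-x}Y,1),\qquad\tilde\Phi=\min(e^{-x}\tilde Y,1).
\]
We have $\int_\bR|\Phi-\tilde\Phi|\,dx=|\log Y-\log\tilde Y|$. We can therefore fix a deterministic $x\in[y+s,y+2s]$ such that
\begin{equation}\label{threshold}
\E|\Phi-\tilde\Phi|\le\E W/s.
\end{equation}

Let $\cH_m$ be the $\sigma$-algebra generated by the layers in $(m,L_J]$ and the values of $H$ and $H'$ at time $L_J$. Let $\cO$ be generated by $\cH_{L_j}$ and the early layers. The slab is independent of $\cO$, and the values of $\phi$ and $\hat H$ at time $L_j$ are $\cH_{L_j}$-measurable. Define
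\[
\tilde q=\E[\tilde\Phi\,|\,\cO]=\E[\tilde\Phi\,|\,\cH_{L_j}],\qquad\Psi_j=\tilde\Phi/\tilde q.
\]
By \eqref{scales} and \eqref{uppertail}, $\tilde q\ge\P(\tilde T\ge y+2s)\ge q$.

\emph{Step 4: Harris' inequality.} For a path $\gamma$ from the origin to time $L_j$, let $\hat H^\gamma$ be the contribution to $\hat H(0)$ of the paths that avoid $\gamma$ in the slab. Write $\cN=\cN_{L_{j-1},L_j}(\phi,H)$. Then
\begin{equation}\label{avoid}
\cN=\sum_\gamma\mu_\phi(\gamma)\frac{\hat H^\gamma}{\hat H(0)}
\le\sum_\gamma\mu_\phi(\gamma)\,\mathbf 1\{\hat H^\gamma\ge e^y\}+\frac{e^y}{Y}.
\end{equation}
Fix $\gamma$, and condition on $\cO$ and on the weights of $\gamma$ in the slab. The variable $\Phi\,\mu_\phi(\gamma)$ is then a constant multiple of $\min(e^{-x},1/Y)$, so it is nonincreasing in the remaining weights of the slab. The variable $\hat H^\gamma$ is nondecreasing in those weights and does not involve the weights of $\gamma$ in the slab. By Harris' inequality and $\hat H^\gamma\le\hat H(0)$,
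\[
\E\bigl[\Phi\,\mu_\phi(\gamma)\mathbf 1\{\hat H^\gamma\ge e^y\}\,\big|\,\cO\bigr]
\le\E[\Phi\,\mu_\phi(\gamma)\,|\,\cO]\ \P(\hat H(0)\ge e^y\,|\,\cO).
\]
Sum over $\gamma$, and use $\Phi e^y/Y\le e^{y-x}\le e^{-s}$ for the last term of \eqref{avoid}. This gives
\begin{equation}\label{harris}
\E[\Phi\,\cN\,|\,\cO]\le\E[\Phi\,|\,\cO]\ \P(\hat H(0)\ge e^y\,|\,\cO)+e^{-s}.
\end{equation}
Replace $\Phi$ by $\tilde\Phi$ on both sides, at a total cost of $2\E[|\Phi-\tilde\Phi|\,|\,\cO]$. Then divide by $\tilde q$ and take expectations. By \eqref{typical}, \eqref{threshold} and \eqref{scales},
\begin{equation}\label{onescale}
\E[\Psi_j\,\cN]\le2\delta+q^{-1}\bigl(e^{-s}+2\,\E W/s\bigr)\le3\delta.
\end{equation}
The same bound holds with $H'$ in place of $H$.

\emph{Step 5: combining the scales.} The variable $\Psi_j$ is $\cH_{L_{j-1}}$-measurable, it is bounded by $1/q$, and $\E[\Psi_j\,|\,\cH_{L_j}]=1$. The variables $\Psi_j-1$ are therefore orthogonal, with variances at most $1/q$. Their average $\bar\Psi-1$ satisfies $\E|\bar\Psi-1|\le(qJ)^{-1/2}\le\delta$.

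Let $\cN_*\le2$ be the minimum in the statement. By \eqref{onescale}, $\E[\bar\Psi\,\cN_*]\le6\delta$. Hence $\E\cN_*\le6\delta+2\delta=\e$.
\end{proof}

\begin{corollary}\label{sync}
In the setting of Proposition \ref{meet}, the expected total variation distance between the laws of the first $l$ steps under $\mu_H$ and $\mu_{H'}$ is at most $\e$.
\end{corollary}

\begin{proof}
Consider pairs of paths from the origin that share a site at some time in $(L_{j-1},L_j]$. Exchanging their initial segments up to the first such site is an involution. It preserves the weight of the pair under $\mu_{\phi_j}\otimes\mu_H$. On the event that the paths meet, their first $l$ steps therefore have the same law. So these laws differ in total variation by at most $\cN_{L_{j-1},L_j}(\phi_j,H)$. The same holds for $H'$. Apply the triangle inequality and minimize over $j$.
\end{proof}

\section{Existence, uniqueness and coalescence}\label{sec:exist}

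We continue to assume $g=0$.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: convergence.} Let $f$ be a terminal condition and put $e_n=\E\log Z^f_n(0)$. Our assumptions on $f$ imply $\E\log Z_n^f(u)=e_{n-t(u)}$ and $e_n=o(n)$. Let $\nu_N$, $N\ge1$, be independent of each other and of everything else, with $\nu_N$ uniform on $\{N+1,\dots,2N\}$. Put $H_N=Z^f_{\nu_N}$. For each fixed $w$, telescoping gives
\begin{equation}\label{cesaro}
\E\log\frac{H_N(0)}{H_N(w)}=\frac1N\sum_{n=N+1}^{2N}\bigl(e_n-e_{n-t(w)}\bigr)\longrightarrow0.
\end{equation}
For large $N$ and $N'$, the pair $(H_N,H_{N'})$ is thus adapted and satisfies \eqref{excess}. This remains true if one member of the pair is built from $f$ and the other from the terminal condition $0$.

By Corollary \ref{sync} with $l=1$, the probabilities
\[
\pi_N(z)=p(z)e^{\w_z}H_N(z)/H_N(0),\qquad z\in\cR,
\]
form a Cauchy sequence in $L^1$, and their limit $\pi(z)$ does not depend on $f$. For $f=0$ the limit is measurable with respect to $\w$ and $(\nu_{N'})_{N'\ge N}$, for every $N$. By the zero-one law applied conditionally on $\w$, it is a function of $\w$.

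By \eqref{cesaro}, the nonnegative variables $-\log\pi_N(z)$ satisfy
\begin{equation}\label{means}
\E[-\log\pi_N(z)]\longrightarrow-\E\w_0-\log p(z).
\end{equation}
Fatou's lemma shows that $\pi(z)>0$ almost surely, and that
\[
B(0,z):=\w_z+\log p(z)-\log\pi(z)
\]
is integrable with $\E B(0,z)\le0$. It is the limit in probability of $\log H_N(0)-\log H_N(z)$.

A shift in time changes the law of $\nu_N$ by $O(1/N)$ in total variation. So $\log H_N(u)-\log H_N(u+z)$ converges in probability to the translate of $B(0,z)$ by $u$. Since $\cR$ generates the lattice, $\log H_N(u)-\log H_N(v)$ converges in probability for all $u$ and $v$. The limit $B(u,v)$ is integrable and covariant. It is a function of the layers after time $\min\{t(u),t(v)\}$, and it inherits properties (a) and (b) of Definition \ref{corrector}. Thus $B$ is a corrector.

\emph{Step 2: the mean.} The function $m(w)=\E B(0,w)$ is additive, and $m\le0$ on $\cR$. Suppose that $m(z_0)=-\delta<0$ for some $z_0\in\cR$. Let $w_n$ attain the maximum in the definition of $\Delta_n$. Iterating Definition \ref{corrector}(b) gives $B(0,w_n)\ge T(0,w_n)$, so $m(w_n)\ge-\Delta_n$. Every path from $0$ to $w_n$ therefore uses the step $z_0$ at most $\Delta_n/\delta=o(n)$ times.

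Fix $\e>0$ and put $k=\lfloor\e n\rfloor$. For a set $S\subset\{1,\dots,n+k\}$ of size $k$, insert the step $z_0$ at the times in $S$ into each path from $0$ to $w_n$. Let $Z_S$ be the total weight of the resulting paths. With the weights in the layers of $S$ omitted, $Z_S$ has the law of $p(z_0)^kZ(0,w_n)$. Jensen's inequality gives
\[
\E\log Z_S\ge-\Delta_n+k\bigl(\E\w_0+\log p(z_0)\bigr).
\]
A given path arises from at most $\binom{k+\lfloor\Delta_n/\delta\rfloor}{k}=e^{o(n)}$ sets $S$. There are at least $(n/k)^k$ sets in all. By Jensen's inequality again,
\[
\E T(0,w_n+kz_0)\ge k\bigl(\log(1/\e)+\E\w_0+\log p(z_0)\bigr)-o(n).
\]
For small $\e$ and large $n$ the right side is positive, contradicting \eqref{meanmedian}. Hence $m=0$, and part (a) is proved.

It follows that the limit in \eqref{means} equals $\E[-\log\pi(z)]$. By Scheff\'e's lemma, $\log\pi_N(z)\to\log\pi(z)$ in $L^1$. The same argument applies at every site, and part (c) follows by additivity.

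\emph{Step 3: uniqueness.} Let $B'$ be a corrector. Given $\e$, let $n=L_J$ be as in Proposition \ref{meet} with $l=1$. Define
\[
H(u)=e^{-B((n,0),u)},\qquad H'(u)=e^{-B'((n,0),u)}.
\]
By Definition \ref{corrector}(a)--(c), these form an adapted pair of solutions up to time $n$. By (d), they satisfy \eqref{excess}. Since $\e$ is arbitrary, Corollary \ref{sync} gives $\pi^{B}(0,z)=\pi^{B'}(0,z)$ almost surely. Hence $B(0,z)=B'(0,z)$ for all $z\in\cR$. The same argument applies at every site, and additivity gives $B=B'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first claim restates Definition \ref{corrector}(b), together with $\E B(0,z)=g$. For the second, the point-to-level polymer gives an initial segment ending at $v$ a probability equal to the weight of that segment times $Z^0_n(v)/Z^0_n(0)$. Apply Theorem \ref{main}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{coal}]
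Apply Proposition \ref{meet} with $H=H'$ built from $B$ as in Step 3 above. Then $\mu_{\phi_j}=\mu_H$ is the law of the $B$-walk. The averaged probability that two independent $B$-walks from the origin never meet after time $l$ is thus at most $\e$. Since $\e$ and $l$ are arbitrary, they meet infinitely often almost surely. By covariance, the same holds from every common starting site.

Any two sites $u$ and $v$ can be reached from a common site, because $\cR$ generates the lattice. With positive quenched probability, two independent $B$-walks from that site pass through $u$ and $v$ respectively. The Markov property completes the proof.
\end{proof}

\section{Zero temperature}\label{sec:zero}

\begin{proof}[Proof of Theorem \ref{zero}]
Let $g=0$, and replace sums by maxima in the definitions of a solution, of $Y$ and of $\hat H^\gamma$. The weights are continuously distributed and independent of the boundary data, so maximizing paths are almost surely unique. Let $\mu_\phi$ be the point mass on the maximizing path.

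\emph{Step 1: meeting.} Proposition \ref{meet} holds with the same proof, after we take
\[
\Phi=\mathbf 1\{Y\ge e^x\},\qquad\tilde\Phi=\mathbf 1\{\tilde Y\ge e^x\}.
\]
Only \eqref{harris} needs a new justification. Given $\cO$ and the weights of $\gamma$ in the slab, the event that $\gamma$ is the maximizer and $Y\ge e^x$ is decreasing in the other weights of the slab. On this event, if the maximizer for $H$ avoids $\gamma$ in the slab, then $\hat H^\gamma=\hat H(0)\ge Y\ge e^y$. Harris' inequality now gives \eqref{harris}, even without the term $e^{-s}$.

Two maximizers from the origin that meet must agree up to the meeting site. So Corollary \ref{sync} also holds: the first steps for $H$ and $H'$ differ with probability at most $\e$.

\emph{Step 2: existence and uniqueness.} The first step for $H$ is the maximizer over $z\in\cR$ of
\[
\w_z+\log p(z)+\log H(z).
\]
The differences $D(z,z')=\log H(z)-\log H(z')$, $z,z'\in\cR$, are independent of layer $1$. Define $D'$ from $H'$ in the same way.

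Suppose that all these differences are bounded by $C$, and that $D(z,z')\ge D'(z,z')+\delta$ for some $z,z'$. Consider the event that $\w_z$ and $\w_{z'}$ exceed the other weights on $\cR$ by a large constant, and that
\[
D'(z,z')<\w_{z'}-\w_z+\log\bigl(p(z')/p(z)\bigr)<D(z,z').
\]
On this event the two first steps are $z$ and $z'$. The support of the weight law is an interval that is unbounded above. So the conditional probability of the event is at least a positive constant depending only on $C$ and $\delta$.

Now take $H=H_N$ and $H'=H_{N'}$ as in Section \ref{sec:exist}. The variables
\[
\log H_N(0)-\log H_N(z)-\w_z-\log p(z)
\]
are nonnegative and have bounded means by \eqref{cesaro}, so the differences are tight. By Step 1 and the previous paragraph, the differences are Cauchy in probability. By the recursion, so is $\log H_N(0)-\log H_N(z)$. As in Step 1 of the proof of Theorem \ref{main}, the limit defines a covariant corrector $B$ that is a function of $\w$ and does not depend on $f$.

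For any corrector $B'$, Step 1 shows that the first steps for $B$ and $B'$ agree almost surely. The same comparison then gives $D=D'$, and hence $B=B'$.

\emph{Step 3: coalescence.} Fix a site $u$ with $t(u)=0$. Repeat the proof of Proposition \ref{meet} with $H=H'$ built from $B$. The reference path $\gamma$ is now the $B$-geodesic from $0$. Let the second path be the $B$-geodesic from $u$, and define $\hat H^\gamma$ using paths from $u$. In \eqref{scales}, require in addition that $\P(|B(0,u)|>s_j)\le q\delta$.

We have $\hat H(u)=\hat H(0)e^{-B(0,u)}$. If $|B(0,u)|\le s$ and $\Phi=1$, and the two geodesics avoid each other in the slab, then
\[
\hat H^\gamma=\hat H(u)\ge e^{x-s}\ge e^y.
\]
As in \eqref{typical},
\[
\P(\hat H(u)\ge e^y)\le\P(\log\hat H(0)\ge y-s)+\delta\le4\delta.
\]
So \eqref{onescale} holds with $6\delta$ in place of $3\delta$, where $\cN$ is the indicator that the two geodesics avoid each other in the slab. Step 5 of that proof shows that they never meet with probability at most $7\delta$. Since $\delta$ is arbitrary, they meet almost surely, and from then on they take the same steps.

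By covariance, the same holds for any two sites with equal times. For sites with different times, first follow the earlier geodesic up to the later time.
\end{proof}

\appendix

\section{An a priori bound}\label{app}

\begin{lemma}\label{apriori}
Assume \eqref{weights}, at positive or zero temperature, and put $\kappa=\frac12+\frac{2d}\theta<1$. Then $g$ exists and is finite, the sequence $\Delta_n$ is subadditive, and $0\le\Delta_n\le Cn^\kappa$. For each $n\ge1$ there is a site $w$ with $t(w)=n$ and $c(w)\le Cn^\kappa$.
\end{lemma}

\begin{proof}
Let $w\in\bL_+$ with $t(w)=n$. Paths from the origin reach at most $Cn^d$ sites in each of the first $n$ layers. The maximum of $|\w_u|$ over those sites has $L^\theta$ norm at most $Cn^{d/\theta}$. Setting one layer to zero changes $\log Z(0,w)$ by at most this maximum. Burkholder's inequality, for the martingale that reveals one layer at a time, gives
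\begin{equation}\label{burk}
\|\log Z(0,w)-\E\log Z(0,w)\|_\theta\le Cn^{1/2+d/\theta}.
\end{equation}
The maximum of $Cn^d$ such centered variables therefore has mean at most $Cn^\kappa$.

Let $b_n=\max_{t(w)=n}\E\log Z(0,w)$. This sequence is superadditive. The previous bound gives
\[
b_n\le\E\log Z_n^0(0)\le b_n+Cn^\kappa.
\]
Decomposing paths of length $2n$ at their midpoint gives, in the same way, $b_{2n}\le2b_n+Cn^\kappa$. Hence $b_n/n$ converges to its finite supremum, and this supremum is $g$. Summing over dyadic scales yields $0\le ng-b_n\le Cn^\kappa$. By \eqref{burk}, the median of $\log Z(0,w)$ is within $Cn^\kappa$ of its mean, which proves the last claim.
\end{proof}

\end{document}
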